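\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\pp{\varphi}
\def\R{\mathbb R}
\def\A{\mathbb A}

\title{Accessibility and ergodicity without center bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pugh and Shub conjectured that an accessible, volume-preserving, partially hyperbolic diffeomorphism is ergodic. Burns and Wilkinson proved this when the center is bunched at every point. We prove it for smooth maps, in any center dimension and without bunching, provided that points with arbitrarily small center exponents are dense in each strong leaf. These points may form a null set. As an application, an elliptic saddle-center or a whiskered KAM-torus of a uniformly accessible symplectic map yields $C^1$-robust ergodicity after a $C^\infty$-small perturbation.
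\end{abstract}

\maketitle

\section{Introduction}

This paper derives ergodicity from accessibility for conservative diffeomorphisms whose center need not be bunched. We first state the general criterion, and then apply it to symplectic maps with saddle-centers and whiskered tori.

\subsection{Accessibility and ergodicity}
Let $M$ be a closed connected manifold of dimension $d$ with a smooth volume $m$. Let $g$ be a partially hyperbolic diffeomorphism, with splitting $E^s\oplus E^c\oplus E^u$ and strong foliations $W^s,W^u$ (see Section~\ref{sec:def}). It is \emph{accessible} if any two points are joined by a path with finitely many legs, each in a strong leaf.

Pugh and Shub \cite{PS} conjectured that accessibility, or even its measurable weakening, implies ergodicity for volume-preserving $C^2$ maps. Burns and Wilkinson \cite{BW} proved this under \emph{center bunching}: at every point, the non-conformality of $Dg|E^c$ is dominated by the strong rates. A single periodic orbit can violate this condition robustly.

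The other known criteria use information about a set of positive volume. The center exponents have prescribed signs in \cite{BDP,RRTU,ACW}, and expansion on average is used in \cite{Co}. Avila, Bochi and Wilkinson \cite{ABW} combine a pointwise form of bunching almost everywhere with an ergodic center disc, which is not a robust object.

Our assumption does not involve typical points. Put
\[
\chi^\pm(z)=\limsup_{i\to+\infty}\frac1i\log\max\bigl\{\|Dg^{\pm i}|E^c_z\|,\ \|(Dg^{\pm i}|E^c_z)^{-1}\|\bigr\}.
\]
We call $g$ \emph{$\delta$-neutral} if $\{\chi^+<\delta\}$ is dense in every leaf of $W^u$ and $\{\chi^-<\delta\}$ is dense in every leaf of $W^s$, in the leaf topology. We call $g$ \emph{$L$-accessible} if at most $L$ legs, of length at most $L$, always suffice. Every accessible map is $L$-accessible for some $L$ \cite{Wi}.

\begin{thma}\label{A}
Let $g$ be a volume-preserving, accessible, partially hyperbolic $C^\infty$ diffeomorphism. If $g$ is $\delta$-neutral for every $\delta>0$, then it is ergodic, and has the Kolmogorov property.

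More precisely, given $L$ and the constants $\lambda,\Lambda$ of \eqref{ph}, there exist $\delta>0$ and $r<\infty$ such that every volume-preserving, $L$-accessible, $\delta$-neutral $C^r$ diffeomorphism satisfying \eqref{ph} has the Kolmogorov property.
\end{thma}

The theorem is proved in Sections~\ref{sec:scales}--\ref{sec:proofA}. It does not settle the whole conjecture, since it uses neutral points, high smoothness and full accessibility.

The proof does not follow density points along a path, because the corners of the path may be far from bunched. We look instead at an invariant function $\pp$ at small scales, and discard the center variables on which it does not depend. The remaining variables are shown to be smooth first integrals of both strong foliations, up to errors smaller than any power of the scale. They can be continued along \emph{every} leg: partial hyperbolicity alone makes a suitable iterate of the leg much shorter than the smooth plaques around it. Accessibility then leaves room for no such variable.

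Several tools come from earlier work. The Fourier argument of Lemma~\ref{trace} is that of de la Llave, Marco and Moriy\'on \cite{LMM}. Interpolation between plaques goes back to Journ\'e \cite{Jo}. The plaques solve a Shilnikov boundary value problem, as in \cite{GT,LT}. The opposition between polynomial jets along strong leaves and non-integrability appears in the templates of Tsujii \cite{Ts} and of Eskin, Potrie and Zhang \cite{EPZ}.

\subsection{Saddle-centers and whiskered tori}
Li and Turaev \cite{LT} create symplectic blenders near whiskered tori and saddle-centers, and ask whether they can produce ergodicity. The obstacle is that the Hopf argument with blenders needs non-zero center exponents. Theorem~\ref{A} lets us use the neutral dynamics near these objects directly.

A \emph{$\delta$-trap} of $f$ is a compact invariant $C^1$ submanifold $\A$ with boundary, with $T\A=E^c$, on which $\|(Df^i|E^c)^{\pm1}\|<e^{\delta i}$ for some $i\ge1$. Let $f$ be smooth and symplectic, with $\dim E^c=2$. If $f$ has a generic saddle-center or a non-degenerate whiskered KAM-torus, in the sense of \cite{LT}, then it has $\delta$-traps for all $\delta$. They are the small discs or annuli bounded by Moser's invariant curves \cite{Mo}.

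\begin{cora}\label{B}
Let $f$ be a volume-preserving, accessible, partially hyperbolic $C^\infty$ diffeomorphism with minimal strong foliations. If $f$ has $\delta$-traps for all $\delta>0$, then it has the Kolmogorov property.
\end{cora}

Below, \emph{conservative} means preserving either $m$ or a fixed symplectic form, and perturbations stay in the same class. A map is \emph{uniformly accessible} if, for some $L$, all maps $C^1$-close to it are $L$-accessible. It is \emph{$C^1$-stably ergodic} if, for some $r$, all $C^r$ maps $C^1$-close to it are ergodic. An \emph{elliptic saddle-center} is a periodic point whose center multipliers are simple, non-real and of modulus one.

\begin{thma}\label{C}
Let $f$ be a conservative, uniformly accessible, partially hyperbolic $C^\infty$ diffeomorphism. Suppose that $f$ has $\delta$-traps for all $\delta>0$, or that $f$ is symplectic and has an elliptic saddle-center. Then $f$ is a $C^\infty$-limit of $C^1$-stably ergodic maps.
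\end{thma}

The stable ergodicity conjecture, as formulated in \cite{ACW}, asks for this combination of smooth approximation and $C^1$ robustness. For smooth symplectic maps we obtain it outside a $C^1$-nowhere dense set.

\begin{cora}\label{D}
The partially hyperbolic symplectomorphisms contain a $C^1$-open and $C^1$-dense set in which every $C^\infty$ map is a $C^\infty$-limit of $C^1$-stably ergodic maps.
\end{cora}

\subsection{Organization of the paper}
Section~\ref{sec:def} fixes the setting. Section~\ref{sec:scales} studies saturated functions at small scales. We construct plaques in Section~\ref{sec:plaques} and first integrals in Section~\ref{sec:window}. Theorem~\ref{A} is proved in Section~\ref{sec:proofA}, and the remaining statements in Section~\ref{sec:pert}.

\section{Definitions and detailed setting}\label{sec:def}

\subsection{Partial hyperbolicity}
The splitting is $Dg$-invariant, and $E^s,E^u$ are non-trivial. In a suitable smooth metric, which we fix, there are constants $0<\lambda<1<\Lambda$ such that $\|Dg^{\pm1}\|\le\Lambda$ and
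\begin{equation}\label{ph}
\begin{aligned}
\sigma^s(z)&:=\|Dg|E^s_z\|\le\lambda\min\{1,\|(Dg|E^c_z)^{-1}\|^{-1}\},\\
\sigma^u(z)&:=\|(Dg|E^u_z)^{-1}\|\le\lambda\min\{1,\|Dg|E^c_z\|^{-1}\}.
\end{aligned}
\end{equation}
Write $d_s,c,d_u$ for the dimensions. We assume $c\ge1$, since the Anosov case is classical. A function is \emph{saturated} if it agrees almost everywhere with a measurable function constant on the leaves of $W^s$, and also with one constant on the leaves of $W^u$.

We use the following standard facts, for $g$ of class $C^r$, $r\ge2$.
\begin{enumerate}
\item The strong leaves are uniformly $C^r$. The bundles and the local leaves depend $\theta$-H\"older continuously on the point, with $\theta=\theta(\lambda,\Lambda)>0$, and continuously on $g$ in the $C^1$ topology \cite{HPS,PSW}.
\item If $g$ preserves $m$, the conditional measures of $m$ on local strong leaves have positive densities, uniformly $C^{r-1}$ along the leaves. This follows from the product formula for these densities; see \cite{LMM} and \cite[Ch.~11]{BDV}.
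\item If $g$ preserves $m$ and all bounded saturated functions are constant, then $g$ has the Kolmogorov property \cite{BP,BW}.
\end{enumerate}

\subsection{Neutral points}
\begin{lem}\label{unif}
There is $C_0=C_0(\lambda,\Lambda)$ with the following property. Let $g$ be $C^2$ and $\delta$-neutral, and let $g'$ be sufficiently $C^1$-close to $g$. For every $\rho>0$ there is $C$ such that each strong unstable disc of $g'$ of radius $\rho$ contains a point $z$ with
\begin{equation}\label{neutral}
\|(Dg'^{\,i}|E^c_z)^{\pm1}\|\le Ce^{C_0\delta i}\qquad(i\ge0).
\end{equation}
The same holds for stable discs and backward iterates.
\end{lem}

\begin{proof}
In the inner half of a unit unstable disc of $g$, take $x$ with $\chi^+(x)<\delta$. If $g^ty$ lies in the unit unstable disc about $g^tx$, then $d(g^ix,g^iy)\le\lambda^{t-i}$. Conjugate the center cocycle along $y$ by the one along $x$. Its $i$-th factor becomes $I+O(e^{2\delta i}\lambda^{\theta(t-i)})$.

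Put $\kappa=3\delta/(\theta\log\lambda^{-1})$. These errors have a small sum over $i\le(1-\kappa)t$, and the remaining steps cost at most $\Lambda^{\kappa t}$. So $\|(Dg^t|E^c_y)^{\pm1}\|<e^{C_0\delta t}$ for all such $y$, once $t$ is large. This condition is open in the disc and in the map. By compactness, finitely many values of $t$ suffice. Repeating the choice gives nested discs, whose intersection is the required point. A disc of radius $\rho$ contains a unit disc after boundedly many iterations.
\end{proof}

\section{Saturated functions at small scales}\label{sec:scales}

\subsection{Scales}
It suffices to prove the second statement of Theorem~\ref{A}. Suppose that it fails. Then for each $k$ there is a volume-preserving, $L$-accessible, $1/k$-neutral map $g=g_k\in C^k$ satisfying \eqref{ph}, with a set $X=X_k$ of intermediate volume whose indicator is saturated. Until Section~\ref{sec:pert}, every object is a sequence indexed by $k$, and estimates hold for large $k$. We pass to subsequences freely.

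Put $a(z)=\max\{1,\|Dg|E^c_z\|\}$. Fix $\rho_0=\rho_0(k)<1$ such that $\sigma^u$ and $a$, and their analogues for $g^{-1}$, vary by a factor at most $\lambda^{-1/3}$ on balls of radius $\rho_0$. Choose $n=n_k\ge k$ so large that all constants attached to $g_k$ are at most $e^{n/k}$. These include $1/\rho_0$, the $C^k$ norms, the inverse angles between the bundles, and the constants in Section~\ref{sec:def} and in \eqref{neutral} for the radius $\rho_0$. We also require that each of $X$ and $M\setminus X$ have a point around which its density is at least $1-1/k$ in all balls of radius at most $e^{-n/k}$. Put $T=\lfloor n\sqrt k\rfloor$.

We use the following terms.
\begin{itemize}
\item A quantity is \emph{moderate} if it is $O(e^{bn})$ for some $b$. It is \emph{small} if it is $O(e^{-bn})$ for some $b>0$, and \emph{negligible} if this holds for all $b$.
\item $A\lesssim B$ means $A\le e^{o(n)}B$, and $A\ll B$ means that $A/B$ is small.
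\item A \emph{scale} is a small positive quantity with moderate inverse. A \emph{window} is a ball whose radius is a scale.
\item $F=O_R(A)$ means $|D^jF|\lesssim AR^{-j}$ for each fixed $j\ge0$. A map is \emph{tame} if it is $O_R(A)$ for a scale $R$ and a moderate $A$. For a tame submersion or immersion we also require the smallest singular value to have a moderate inverse.
\item A \emph{test function} is tame and compactly supported in the window at hand. For distributions, $D\approx D'$ means that $\langle D-D',\psi\rangle$ is negligible for every test function $\psi$. For numbers and tame maps it means that the difference is negligible.
\end{itemize}

Three remarks will be used repeatedly. An estimate valid for every sequence of choices is uniform in the choice. A negligible tame function has negligible derivatives, by the interpolation inequalities. Finally, by Taylor's formula, a tame function that is $O_R(A)$ and has negligible derivatives of all orders at a point is negligible at distances $\ll R$ from that point.

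An \emph{adapted chart} at $z$ is $\exp_z$ composed with a linear map that identifies $\R^c,\R^{d_s},\R^{d_u}$ isometrically with $E^c_z,E^s_z,E^u_z$. Its coordinates are $(x,s,u)$, with the maximum norm. In a window of such a chart, the bundles make small angles with the coordinate planes. A \emph{center disc} is a tame immersion of a window of $\R^c$ into $M$ whose tangent planes make a small angle with $E^c$.

\subsection{Traces}
Let $\pp$ be any saturated function with $|\pp|\le1$.

\begin{lem}\label{trace}
Each sufficiently smooth $c$-dimensional disc $\gamma$ transverse to $E^s\oplus E^u$ carries a function $\pp_\gamma$ with $|\pp_\gamma|\le1$, the \emph{trace} of $\pp$, such that the following hold.
\begin{enumerate}
\item[(i)] $\pp_{\gamma\circ h}=\pp_\gamma\circ h$ and $(\pp\circ g)_\gamma=\pp_{g\circ\gamma}$. In a chart foliated by such discs, $\pp_\gamma=\pp\circ\gamma$ on almost every disc.
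\item[(ii)] Let $\rho$ be a scale. In an adapted chart, let $\gamma_t(x)=(x,0,0)+\zeta(t,x)$ for $|x|\le\rho$, $|t|\le1$, where $|\partial_t^\mu\partial_x^j\zeta|\lesssim\rho^{1-j}$ and $|\partial_x\zeta|\le1/2$. For a test function $\psi=O_\rho(1)$, all derivatives of $t\mapsto\int\pp_{\gamma_t}\psi$ are $\lesssim\rho^c$.
\item[(iii)] Given a center disc $\gamma$, a test function $\psi$ and a scale $r$, there is $b$, depending only on the exponents in their bounds, with the following property. If $|\partial_t^\mu\partial_x^j\zeta|\lesssim e^{-bn}r^{-j}$ for $|t|\le1$, then all derivatives of $t\mapsto\int\pp_{\gamma+\zeta(t,\cdot)}\psi$ are $\lesssim e^{bn}$.
\end{enumerate}
\end{lem}

\begin{proof}
In the setting of (ii), magnify the chart by $1/\rho$ and put $\Theta_t(x,v)=\gamma_t(x)+(0,v)$, where $v=(s,u)$. For a compactly supported amplitude $\omega(x,v)$ with all derivatives $\lesssim1$, consider
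\[
J(v)=\int\pp(\Theta_t(x,v))\,\omega(x,v)\,dx.
\]
Its Fourier transform is an integral of $\pp$ over $M$ against a smooth amplitude times $e^{-i\xi\cdot v}$. If $|\xi_s|\ge|\xi_u|$, the phase has derivative at least $|\xi|/2$ along $E^s$ on the support. Disintegrate $m$ along $W^s$ and integrate by parts on each leaf, where $\pp$ is constant. If $|\xi_u|>|\xi_s|$, use $W^u$. This gives $|\hat J(\xi)|\lesssim(1+|\xi|)^{-j}$ for every $j$. Hence $J$ has a version with all derivatives $\lesssim1$.

For fixed large $k$, the same computation applies near any transverse disc $\gamma$, in a tubular parametrization $\Theta$. It shows that $\pp\circ\Theta(x,\varrho v)$ converges weakly, as $\varrho\to0$, to a function $\pp_\gamma(x)$ independent of $v$. After this rescaling, two tubular parametrizations differ by a map converging in $C^1$ to $(x,v)\mapsto(x,A(x)v)$. So the limit is intrinsic, which gives (i).

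The derivative $\partial_t(\pp\circ\Theta_t)$ is a combination of the $(x,v)$-derivatives of $\pp\circ\Theta_t$ with smooth coefficients. Thus each $\partial_t^\mu J$ is a sum of $v$-derivatives of functions of the same form as $J$. This proves (ii). For (iii), cut $\gamma$ into moderately many pieces of a sufficiently small radius $\rho$, write them as graphs in adapted charts, and apply (ii).
\end{proof}

By (iii), the traces on a tame family of center discs depend tamely on the parameter, when paired with a test function. Also $\pp_\gamma\approx\pp_{\gamma'}$ if $\gamma\approx\gamma'$.

\subsection{Irreducible functions}
A function $\Phi$ with $|\Phi|\le1$ on a window of $\R^q$ is \emph{irreducible} if, on every subwindow and along every subsequence, a tame vector field $Y$ with $Y\cdot d\Phi\approx0$ is negligible. We allow $q=0$. Maps into the window of $\Phi$ are always required to stay a scale away from its boundary. This will be preserved, since we only shrink windows and make negligible changes.

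\begin{lem}\label{irr}
\begin{enumerate}
\item[(i)] Let $\Psi$ be a function on a window with $|\Psi|\le1$. Along a subsequence and on a subwindow, $\Psi\approx\Phi\circ F_0$, where $\Phi$ is irreducible and $F_0$ is a tame submersion.
\item[(ii)] Let $\Phi$ be irreducible and $F_0$ a tame submersion. Let $G(x,t)$ and $G'(x,t)$ be tame and equal to $F_0(x)$ at $t=0$. If the Taylor coefficients in $t$ of $\Phi\circ G$ and $\Phi\circ G'$ are related by $\approx$ up to order $i$, then so are those of $G$ and $G'$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that $Y\cdot d\Psi\approx0$ and $Y$ is not negligible. On a subwindow and a subsequence, a tame flow box turns $Y$ into a moderate multiple of $\partial_{x_1}$. Then $\Psi$ is $\approx$ its average in $x_1$ against a bump function. Repeat this until the function is irreducible.

(ii) By induction on the order, it suffices to show that a tame $Y(x)$ with $Y\cdot(d\Phi)\circ F_0\approx0$ is negligible. Near any point, choose tame coordinates $(y,y')$ with $F_0=y$. Use test functions concentrated at an arbitrarily small scale near $y'=y_0'$. They give $Y(\cdot,y_0')\cdot d\Phi\approx0$, so $Y(\cdot,y'_0)$ is negligible.
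\end{proof}

\section{Plaques}\label{sec:plaques}

\begin{defi}
A \emph{stable plaque} of radius $R$, a scale, is a map $P(x,s)$ into $M$, defined for $|x|,|s|\le R$, with the following properties for some small $\eta$. In adapted charts along the orbit of the \emph{base point} $P(0,0)$, write
\[
g^iP(x,s)=z_i(x)+w_i(x,s),\qquad w_i(x,0)=0,\qquad 0\le i\le T.
\]
\begin{enumerate}
\item[(P1)] $P(x,s)=(x,s,0)+O_R(\eta R)$.
\item[(P2)] $z_i=O_R(\eta)$ and $w_i=O_R(\lambda^{i/2}R)$. The $z_i$ are center discs, uniformly in $i$.
\item[(P3)] Each \emph{fiber} $P(x,\cdot)$ is negligibly close to the leaf $W^s(P(x,0))$.
\end{enumerate}
\emph{Unstable plaques} $P(x,u)$ are defined using $g^{-1}$.
\end{defi}

The restriction of a plaque to a smaller window about $(x_1,0)$ is again a plaque. Since $w_T$ is negligible, Lemma~\ref{trace} applied at time $T$ shows that
\begin{equation}\label{inv}
\pp_\gamma\approx\pp_{P(\cdot,0)}\quad\text{for every center disc }\gamma(x)=P(x,s(x)).
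\end{equation}

The next lemma produces plaques much larger than their spacing. Put
\[
\eps=\frac{\log\lambda^{-1}}{6\log\Lambda},\qquad
\varpi(z,\tau)=\prod_{i<\tau}\lambda^{-1/3}\sigma^u(g^iz).
\]
Note that $\Lambda^{-\tau}\le\varpi(z,\tau)\le\lambda^{2\tau/3}$.

\begin{lem}\label{plaque}
Let $R$ be a scale, and let $\varpi=\varpi(z,\tau)$ satisfy $\varpi\le R^{1+\eps}\le\Lambda\varpi$. There is a stable plaque of radius $R$, with $\eta=R^\eps$, whose base point $p\in W^u(z)$ satisfies
\[
d_u(g^ip,g^iz)\le\varpi(g^iz,\tau-i)\qquad(0\le i\le\tau).
\]
In particular, every point lies within $R^{1+\eps}$ of the base points of a stable and of an unstable plaque of radius $R$.
\end{lem}

\begin{proof}
Note that $\tau=O(n)$. Choose $p$ so that $g^\tau p$ satisfies \eqref{neutral} and lies in the unstable disc of radius $\rho_0$ about $g^\tau z$. Backward induction gives the distance estimate. Put
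\[
B_i=\prod_{l<\min(i,\tau)}a(g^lp),\qquad S_i=\prod_{l<i}\lambda^{-1/2}\sigma^s(g^lp)\le\lambda^{i/2}.
\]
Since $\sigma^ua\le\lambda$, we have $B_i\le\lambda^{\tau/3}/\varpi\le\varpi^{2\eps-1}$. Hence $RB_i\lesssim\eta$. By \eqref{neutral} and the choice of $T$, the center cocycle from time $l$ to time $i\le T$ has norm $\lesssim B_i/B_l$. For $l\ge\tau$ its inverse has norm $\lesssim1$.

In the adapted charts, $g$ has the form $D_i+N_i$. Here $D_i$ is linear and block diagonal, and $N_i$ vanishes to second order at $0$ and has derivatives $\lesssim1$.

\emph{The base disc.} Solve $z_{i+1}=D_iz_i+N_i(z_i)$, where $z_0$ has center component $x$ and stable component $0$, and $z_T$ has unstable component $0$. Use the norm $\sup|z_i|/(RB_i)$. Solve the linear problem forward in $x,s$ and backward in $u$. Its solution operator has norm $\lesssim T\lesssim1$, by the bounds above and $\sigma^ua\le\lambda$. The nonlinear operator has all derivatives $\lesssim\eta$. The contraction principle with parameters gives a solution that differs from the linear one by $O_R(\eta RB_i)$.

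\emph{The fibers.} Solve
\[
w_{i+1}=D_iw_i+N_i(z_i+w_i)-N_i(z_i),
\]
where $w_0$ has stable component $s$, and $w_T$ has zero center and unstable components. Use the norm $\sup|w_i|/(RS_i)$. The linear solution operator is bounded by \eqref{ph}, and the nonlinear operator again has derivatives $\lesssim\eta$. The solution differs from the linear one by $O_R(\eta RS_i)$. So $P=z_0+w_0$ satisfies (P1) and the bounds in (P2).

The true stable leaf of $z_0(x)$ solves the same equation, with $|w_i|\lesssim\lambda^{i/4}RS_i$. It violates the condition at time $T$ by $\lesssim\lambda^{T/4}$ in our norm. This gives (P3).

Finally, the vectors $v_i=Dz_i(x)\xi$ satisfy $v_{i+1}=(D_i+E_i)v_i$ with $\|E_i\|\lesssim\eta$. Their stable component vanishes at time $0$ and their unstable component at time $T$. By domination, both components are $\lesssim\eta|v_i|$ at all times. Thus $|v_i|\gtrsim(2\Lambda)^{-\tau}|\xi|$ for $i\le\tau$. For $i>\tau$, the bounds on the center cocycle and its inverse give $|v_i|\gtrsim|v_\tau|$. So the $z_i$ are center discs, uniformly in $i$.
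\end{proof}

\section{First integrals}\label{sec:window}

Fix an irreducible function $\Phi$ on a window of $\R^q$.

\begin{defi}
A tame submersion $F$ from a window of $M$ to $\R^q$ \emph{represents} $\pp$ if $\pp\approx\Phi\circ F$, and $F$ has negligible oscillation on each local strong leaf in the window.
\end{defi}

In this case $dF$ is negligible on $E^s\oplus E^u$. So $F\circ\gamma$ is a tame submersion for every center disc $\gamma$ in a smaller concentric window. Moreover,
\begin{equation}\label{restr}
\pp_\gamma\approx\Phi\circ F\circ\gamma.
\end{equation}
Indeed, both sides depend tamely on a translation of $\gamma$, and their averages over the translations in any window agree up to a negligible error.

\begin{prop}\label{window}
Let $V$ be a stable or unstable plaque of radius $R$. Suppose that $\pp_{V(\cdot,0)}\approx\Phi\circ F_0$, where $F_0=O_R(A)$ is a tame submersion. For every scale $\ell\ll R$, the function $\pp$ is represented on the ball of radius $\ell$ about $V(0,0)$ by a map $F$ with $F\circ V(x,\cdot)\approx F_0(x)$.
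\end{prop}

\begin{proof}
By symmetry, let $V$ be stable. Shrink $R$ so that $R^{1+\eps/2}\ll\ell\ll R$. Take an unstable plaque $H$ of radius $R$ based within $R^{1+\eps}$ of $V(0,0)$. The two plaques meet in a center disc $H(h(x),u_0(x))=V(x,s_0(x))$. We use the chart
\[
\Xi(x,s,u)=H(h(x),u_0(x)+u)+V(x,s_0(x)+s)-V(x,s_0(x)).
\]
In it, $H=\{s=0\}$, $V=\{u=0\}$, and their fibers are the sets $x=\mathrm{const}$. By \eqref{inv}, the trace on any center disc in $H$ or $V$, parametrized by $x$, is $\approx\Phi\circ F_0(x)$.

We work in the ball of radius $10\ell$. In units of $\ell$, the plaques of radius $R$ and the strong leaves are graphs whose $j$-th derivatives are $\lesssim\vartheta^j$ for $j\ge1$, with some small $\vartheta\ge\ell/R$. If $q=0$, only Step 6 is needed.

\medskip\noindent\textbf{(1) The candidate.}
For each $N$, fix points $u_\alpha$ in the unit ball of $\R^{d_u}$ at which interpolation by polynomials of degree at most $N$ is uniquely solvable. Call a sequence $N=N_k\to\infty$ \emph{admissible} if it grows so slowly that the constants depending on $N$ are $\lesssim1$.

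Take stable plaques $V_\alpha$ of radius $R$ based within $R^{1+\eps}$ of $(0,0,\ell u_\alpha)$. Each is a graph $u=\beta_\alpha(x,s)$. Let $\pi_\alpha(x,s)$ be the $x$-coordinate of the point where the fiber of $V_\alpha$ through $(x,s,\beta_\alpha)$ meets $H$. Put $F_\alpha=F_0\circ\pi_\alpha$.

Let $e_\alpha(x,s,\cdot)$ be the Lagrange polynomials for the nodes $\beta_\alpha(x,s)$. Define
\[
F^N(x,s,u)=\sum_\alpha e_\alpha(x,s,u)F_\alpha(x,s).
\]
Then $F^N(x,0,u)=F_0(x)$ and
\begin{equation}\label{FN}
|\partial_{x,s}^j\partial_u^\nu F^N|\lesssim A(\vartheta/\ell)^j\ell^{-|\nu|}.
\end{equation}

By a \emph{graph} we now mean a tame $\beta(x,s)$, defined on a window about a point $(x,0)$, with small first derivatives and $|\beta|\le10\ell$. Let $\pp[\beta]$ be the trace on $x\mapsto(x,s,\beta(x,s))$. It is a smooth function of $s$ with values in distributions. For a map $G$, put $G[\beta]=G(x,s,\beta(x,s))$. Write $\equiv_i$ when the Taylor coefficients at $s=0$ are related by $\approx$ up to order $i$, and $\equiv$ when this holds for all $i$. By \eqref{inv},
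\begin{equation}\label{nodes}
\pp[\beta_\alpha]\equiv\Phi\circ F_\alpha.
\end{equation}

\medskip\noindent\textbf{(2) Interpolation of $\pp$ along $H$.}
We claim that, for every graph $\beta$,
\begin{equation}\label{interp}
\pp[\beta]\equiv\sum_\alpha e_\alpha[\beta]\,\pp[\beta_\alpha].
\end{equation}
The key estimate is the following. Given a test function $\psi$ and a multi-index $\mu$, there is $b'$, depending only on $\mu$ and on the exponents of the data, such that for \emph{all} $j$
\begin{equation}\label{key}
\bigl|\partial_\tau^j\partial_s^\mu\langle\pp[\tau\beta],\psi\rangle\bigr|_{s=0}\lesssim e^{b'n}(\ell/R)^j\qquad(0\le\tau\le1).
\end{equation}

To prove it, choose a scale $r\le\ell$ with $\beta=O_r(\ell)$. Write $\tau=\tau_0+\tau'R/(100\ell)$, and use the variables $(x/r,s/\varrho,\tau')$, where $\varrho\le r$ is chosen below. By (P2) for $H$,
\[
g^{-i}\,\Xi(x,s,\tau\beta)=z_i(h(x))+w_i\bigl(h(x),u_0(x)+\tau\beta(x,0)\bigr)+y_i,
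\]
where $y_i$ vanishes at $s=0$. In these variables, the term $w_i$ has all derivatives $\lesssim\lambda^{i/2}$, and $y_0$ has all derivatives $\lesssim\varrho/r$. By the mean value formula, $y_{i+1}=M_iy_i$, where $M_i$ differs from the linear part of $g^{-1}$ by a term small in $C^j$, as long as $y_i$ is small in $C^j$. Hence $\|y_{i+1}\|_{C^j}\le2\Lambda\|y_i\|_{C^j}$.

Let $b$ be given by Lemma~\ref{trace}(iii) for the discs $z_i\circ h$. It does not depend on $i$. Choose $i=O(n)$ with $\lambda^{i/2}\le e^{-2bn}$, and then $\varrho=(2\Lambda)^{-i}e^{-2bn}r$. That lemma, applied to $\pp\circ g^i$, bounds all derivatives in $(s/\varrho,\tau')$ by $\lesssim e^{bn}$. This proves \eqref{key}.

Now expand $\pp[\tau\beta]$ and $\pp[\tau\beta_\alpha]$ in $\tau$, to a fixed order $j$, with integral remainder. At $\tau=0$ we have $\partial_\tau^l\pp[\tau\beta]=(\beta\cdot\partial_u)^l\pp|_{u=0}$. So the Taylor polynomials are polynomials in $\beta$, with distributions as coefficients, and interpolation reproduces them exactly. By \eqref{key}, the remainders contribute $\lesssim e^{b'n}(\ell/R)^{j+1}$ to a given coefficient in $s$, with $b'$ independent of $j$. Since $j$ is arbitrary, \eqref{interp} follows.

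\medskip\noindent\textbf{(3) The jets of $\pp$ along $H$.}
We show by induction on $i$ that, for all admissible $N$ and all graphs $\beta$,
\begin{equation}\label{jets}
\pp[\beta]\equiv_i\Phi\circ F^N[\beta].
\end{equation}
The case $i=0$ is \eqref{inv}. For $i\ge1$, put $N'=\lfloor N/i\rfloor$. Let $G$ be the Taylor polynomial of $F^{N'}$ in $s$ of order $i-1$. The induction hypothesis, \eqref{nodes} and Lemma~\ref{irr}(ii) give $F_\alpha\equiv_{i-1}G[\beta_\alpha]$. Therefore
\[
\pp[\beta_\alpha]-\Phi\circ G[\beta_\alpha]\equiv_i(F_\alpha-G[\beta_\alpha])\cdot(d\Phi)\circ F_0.
\]
Multiply by $e_\alpha[\beta]$ and sum over $\alpha$. Both $G$ and the Taylor coefficients of $\Phi\circ G$ up to order $i$ are polynomials in $u$ of degree at most $iN'\le N$. Interpolation reproduces them exactly. With \eqref{interp} we get
\[
\pp[\beta]-\Phi\circ G[\beta]\equiv_i(F^N-G)[\beta]\cdot(d\Phi)\circ F_0.
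\]
Interpolation also gives $F^N[\beta]\equiv_{i-1}G[\beta]$. So the right-hand side is $\equiv_i\Phi\circ F^N[\beta]-\Phi\circ G[\beta]$. This proves \eqref{jets}.

\medskip\noindent\textbf{(4) Invariance along stable leaves.}
Fix an admissible $N$ and put $F=F^N$. Take a stable plaque $P$ of any radius $r\ll\ell$, based within $r^{1+\eps}$ of a point of $H$. Write it as a graph $\beta$, with projection $\pi$ to $H$ along its fibers. Then $\pp[\beta]\equiv\Phi\circ F_0\circ\pi$. By \eqref{jets} and Lemma~\ref{irr}(ii), $F[\beta]\equiv F_0\circ\pi$.

Thus $F$ has negligible oscillation on a subwindow of the central fiber of $P$. By (P3), the same holds on a subwindow of the true stable leaf. By \eqref{FN}, the restriction of $F$ to this leaf is $O_{\ell/\vartheta}(A)$. Taylor's formula now shows that $F$ has negligible oscillation on the \emph{whole} leaf in our ball.

Such leaves pass within $O(r^{1+\eps})$ of every point of $H$. The foliation is H\"older and $r$ is an arbitrary scale. Hence $F$ has negligible oscillation on every local stable leaf in the ball of radius $5\ell$.

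\medskip\noindent\textbf{(5) Invariance along unstable leaves.}
Exchange the roles of $s$ and $u$ in Steps 1--4. We obtain a map $F'$, equal to $F_0(x)$ on $V$, with negligible oscillation on unstable leaves. We show that $F\approx F'$.

Apply \eqref{jets} to constant graphs and differentiate in $u$. The Taylor coefficients of $\pp$ and $\Phi\circ F$ in $(s,u)$ at $s=u=0$ are then related by $\approx$. The same holds for $F'$. By Lemma~\ref{irr}(ii), $F$ and $F'$ have the same Taylor coefficients there, up to negligible errors.

It remains to check that, for every $b$, the map $F$ is within $e^{-bn}$ of its Taylor polynomial in $(s,u)$ of some fixed degree. The argument for $F'$ is the same. By \eqref{FN} we may truncate in $s$. Each coefficient $Y_\mu^N(x,u)$ of $s^\mu$ is a polynomial in $u$. By \eqref{jets} and Lemma~\ref{irr}(ii), $Y^N_\mu\approx Y^{N'}_\mu$ for every admissible $N'\le N$. So the terms of $Y_\mu^N$ of degree greater than $N'$ are negligible, however slowly $N'$ tends to infinity. A diagonal argument gives a fixed degree beyond which their sum is at most $e^{-bn}$. Hence $F\approx F'$.

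\medskip\noindent\textbf{(6) The representation.}
Let $y$ lie in the ball of radius $2\ell$. Put $r_1=R$ and $r_{i+1}=r_i^{1+\eps/2}$. Take plaques $P_i$ of radius $r_i$ based within $r_i^{1+\eps}$ of $y$, stable for odd $i$ and unstable for even $i$. Put $P_0=H$. Since $r_i^{1+\eps}\ll r_{i+1}$, consecutive plaques meet in a center disc.

The trace of $\pp$ is invariant along the fibers by \eqref{inv}. The map $F$ is invariant along them by Steps 4 and 5 and (P3). The projections along the fibers have derivatives close to the identity. By induction on $i$, for $\gamma=P_i(\cdot,0)$ restricted to $|x|\le\min(r_i,\ell)/2$, we obtain
\begin{equation}\label{chain}
\pp_\gamma\approx\Phi\circ F\circ\gamma.
\end{equation}
Moreover, the smallest singular value of $D(F\circ\gamma)$ is $\gtrsim$ the minimum of that of $DF_0$. Taking $i$ large and using \eqref{FN}, we see that $F$ is a tame submersion at $y$, also along $E^c$.

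Let $\Psi$ be a test function on the ball of radius $\ell$. Fix a large $i$, put $\rho=r_{i+1}$, and split $\Psi$ by a partition of unity at scale $\rho$. Foliate the support of each piece by the flat discs $(s,u)=\mathrm{const}$ of an adapted chart. Each flat disc differs by $O_\rho(\rho\,r_i^{\eps_1})$ from the disc \eqref{chain} constructed for its center, suitably reparametrized. Here $\eps_1>0$ depends only on $\lambda,\Lambda$.

By Lemma~\ref{trace}(ii), passing from one disc to the other changes the pairing with $\pp$ by $\lesssim\rho^cr_i^{\eps_1}\sup|\Psi|$. The same estimate holds for $\Phi\circ F$, with a moderate factor independent of $i$. This follows by a change of variables, since $F$ is a tame submersion on these discs. Integrating over the discs and summing over the pieces gives
\[
\Bigl|\int(\pp-\Phi\circ F)\Psi\Bigr|\lesssim e^{bn}r_i^{\eps_1},
\]
with $b$ independent of $i$. So the integral is negligible. Finally, $F\approx F'=F_0(x)$ on $V$.
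\end{proof}

\section{Continuation along paths: proof of Theorem~\ref{A}}\label{sec:proofA}

\begin{prop}\label{leg}
Suppose that $F$ represents $\pp$ on a window centered at $z$. Let $y$ be joined to $z$ by an unstable leg of length at most $L$. Then some $F'$ represents $\pp$ on a window centered at $y$. Moreover, there is a scale $r$ such that $F'(y')\approx F(z')$ for every unstable leg of length at most $L$ from $z'\in B(z,r)$ to $y'\in B(y,r)$. The same holds for stable legs.
\end{prop}

\begin{proof}
Let $r_0$ be a scale, smaller than the radius of the window, with $F=O_{r_0}(A)$. Choose $t'=O(n)$ with $\lambda^{2t'/3}\ll r_0$, and then $t=\lfloor bn\rfloor$ with $b$ large. Put $z^*=g^{-t}z$ and define $R$ and $\ell$ by
\[
R^{1+\eps}=\varpi(z^*,t+t'),\qquad \ell=R^{1+\eps/2}.
\]
If $b$ is large enough, then $R^\eps\ll r_0$ and $\varpi(z^*,t)\le\Lambda^{t'}R^{1+\eps}\ll\ell$.

Let $P$ be the plaque of Lemma~\ref{plaque} for $z^*$ and $\tau=t+t'$, with base point $p$. We have $d(g^tp,z)\ll r_0$, so $g^tP$ lies in the window of $F$ by (P2). The map $F_0=F\circ z_t$ is a tame submersion and is $O_R(A)$. By \eqref{restr},
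\[
(\pp\circ g^t)_{P(\cdot,0)}\approx\Phi\circ F_0.
\]
Proposition~\ref{window} gives a map $F^*$ representing $\pp\circ g^t$ on $B(p,\ell)$. The preimage of the leg under $g^t$ has length $\lesssim\varpi(z^*,t)\ll\ell$, so it lies well inside this ball. Therefore $F'=F^*\circ g^{-t}$ represents $\pp$ near $y$.

If $r$ is a sufficiently small scale, the preimage of the leg from $z'$ to $y'$ also lies in the ball. Its leaf meets $P$ at a point $p'=P(x,s)$, so close to $p$ that $g^tp'$ and $z'$ lie on one local unstable leaf in the window of $F$. Then
\[
F'(y')\approx F^*(p')\approx F_0(x)\approx F(g^tp')\approx F(z'),
\]
where the third relation uses (P3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\pp$ be the indicator of $X$. Take any stable plaque and apply Lemma~\ref{irr}(i) to the trace on its base disc. After restricting the plaque, Proposition~\ref{window} gives a point $z_0$ and a map $F$ representing $\pp$ near $z_0$, for some irreducible $\Phi$ in $q$ variables. By Proposition~\ref{leg} and $L$-accessibility, $\pp$ is represented near every point of $M$, with the same $\Phi$.

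Suppose that $q=0$. Then $\Phi$ is a number, and $\pp\approx\Phi$ on a window around any prescribed point. At the chosen density point of $X$ this gives $\Phi\to1$. At the chosen density point of $M\setminus X$ it gives $\Phi\to0$. This is a contradiction.

Suppose that $q\ge1$. For each $y\in M$, select measurably a path from $z_0$ to $y$ with $2L$ alternating legs, possibly trivial, of length at most $L$. Its corners define a point of $M^{2L}$. Let $\mu$ be the image of the normalized volume under this selection. There is a selected path $\omega$ such that
\begin{equation}\label{mass}
\mu(B(\omega,2^{-j}))\ge c_0\,2^{-j(2Ld+1)}\qquad\text{for all }j,
\end{equation}
with $c_0>0$ independent of $k$. Indeed, the paths violating the $j$-th inequality have measure $O(c_02^{-j})$, by a covering argument.

Apply Proposition~\ref{leg} along the legs of $\omega$. We obtain a tame submersion $F'$ near its endpoint and a scale $r$ such that every selected path in $B(\omega,r)$ ends at a point $y$ with $F'(y)\approx F(z_0)$. Since $q\ge1$, these points form a set of negligible volume. By \eqref{mass}, that volume has a moderate inverse. This is again a contradiction.

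So for some $\delta$ and $r$ no set $X$ exists. All bounded saturated functions are then constant, and the Kolmogorov property follows.
\end{proof}

\section{Creation of neutral points: proof of Theorem~\ref{C}}\label{sec:pert}

The asymptotic conventions are no longer in force. We say that the unstable leaves of $g$ \emph{reach} an open set $U$ if every strong unstable disc has a forward iterate meeting $U$. For stable leaves we use backward iterates. It suffices to test discs of radius $1$, so these properties are $C^1$-open by compactness.

\begin{lem}\label{trap}
Let $\A$ be a $\delta$-trap of $f$. There is a non-empty open set $U$ with the following property. If $g$ is $C^1$-close to $f$ and equal to $f$ near $\A$, and if its stable and unstable leaves reach $U$, then $g$ is $\delta$-neutral.
\end{lem}

\begin{proof}
Let $U$ be a small ball about an interior point of $\A$. The local stable leaves through a neighborhood of this point in $\A$ form a topological disc of dimension $c+d_s$. By Brouwer's theorem, every local unstable leaf through $U$ meets this disc. The forward orbits of its points converge to $\A$, so they have $\chi^+<\delta$. The argument for $\chi^-$ is symmetric.
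\end{proof}

Corollary~\ref{B} follows from this lemma, with $g=f$, and Theorem~\ref{A}.

\subsection{Escape from the complement of an open set}
\begin{lem}\label{escape}
Let $f$ be $C^2$, volume-preserving and accessible, and let $U_0$ be a non-empty open set. The set $K_T=\{z:f^tz\notin U_0\text{ for }1\le t\le T\}$ has volume at most $Ce^{-c_1T}$, for some $C,c_1>0$.
\end{lem}

\begin{proof}
Let $\mathcal G^u$ and $\mathcal G^s$ be the compact convex sets of Gibbs $u$-states of $f$ and $f^{-1}$. The support of a Gibbs $u$-state is a union of unstable leaves \cite[Ch.~11]{BDV}. By accessibility, every measure in $\mathcal G^u\cap\mathcal G^s$ has full support. So the two sets have neighborhoods such that every probability measure lying in both charges $U_0$.

We use the large deviation theorem of \cite{CYZ}. For a continuous $\psi$ and $\eps'>0$, the points whose Birkhoff average over time $T$ is at distance at least $\eps'$ from $\{\int\psi\,d\nu:\nu\in\mathcal G^u\}$ form a set of exponentially small volume. By convexity, finitely many functions $\psi$ control a neighborhood of $\mathcal G^u$. The same holds for $\mathcal G^s$. The empirical measure of an orbit segment is the same for $f$ and $f^{-1}$, and $m$ is invariant. Hence it lies in both neighborhoods, outside a set of exponentially small volume.
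\end{proof}

\subsection{Making every leaf reach an open set}
\begin{prop}\label{reach}
Let $f$ be $C^\infty$, conservative and accessible. Let $\A$ be a $\delta$-trap and $U$ a non-empty open set. There is a conservative $g$, arbitrarily $C^\infty$-close to $f$ and equal to $f$ near $\A$, whose unstable leaves reach $U$.
\end{prop}

\begin{proof}
Fix $r\ge2$ and put $K=r+3$. A \emph{$u$-disc} is a disc tangent to a narrow unstable cone, with curvature below a fixed bound. We choose this class to be preserved by all maps $g$ that are $C^2$-close to $f$.

Bounded distortion gives the following estimate. Let $\Delta$ be a $u$-disc of radius $\varrho$, and let $R\le\min(1,\varrho\lambda^{-i})$. Suppose that a set $S$ meets each $u$-disc of radius $R$ in at most $l$ sets of diameter $\tau$. Then
\begin{equation}\label{dist}
\text{the proportion of $\Delta$ sent into $S$ by $g^i$ is at most }Cl(\tau/R)^{d_u}.
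\end{equation}

\medskip\noindent\textbf{(1) A region that can be avoided.}
Let $\Sigma^0$ be a finite union of small compact discs of codimension $d_u$, transverse to the cone and disjoint from $\A$, such that each unstable disc of radius $1/2$ crosses the interior of one of them. Take $t$ large, and put $\varrho=\lambda^t$ and $\rho=\varrho\lambda^t$.

In a $u$-disc of radius $\varrho$, consider the points whose $i$-th iterate is within $5\varrho\lambda^{t-i}$ of $\Sigma^0$ for some $1\le i\le t$. By \eqref{dist}, their proportion is $O(t\lambda^{td_u})$. So there is a subdisc that stays $3\rho$ away from $\Sigma^0$ for $t$ steps and is mapped onto a $u$-disc of radius $\varrho$. By repeating this, for every $g$ near $f$, each unstable disc contains a point whose forward orbit eventually stays $3\rho$ away from $\Sigma^0$. We may assume that $\A$ is also $3\rho$ away from $\Sigma^0$. Fix $t_1$ with $2\lambda^{t_1}<\rho$.

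\medskip\noindent\textbf{(2) Transversals without early returns.}
Take an open set $U_0$ with closure in $U$, and let $c_1$ be given by Lemma~\ref{escape}. Choose $A$, then $J$, then $t_0\ge t_1$, so that
\[
Ac_1>2Kd,\qquad JAc_1/2>d(K+1+A\log\Lambda)/\theta,
\]
and $J\lambda^{t_0}$ is small compared with the constants in \eqref{dist}.

We choose discs $\Sigma_i$ of codimension $d_u$ in the $\rho$-neighborhood of $\Sigma^0$ with three properties. Each has the form $\{y=0\}$, $y\in\R^{d_u}$, in a conservative chart of bounded distortion, and is transverse to the cone. The sets $f^t\Sigma_i$, $0\le t\le t_0$, are pairwise disjoint. Each unit unstable disc crosses the concentric half of some $\Sigma_i$.

To find them, note that points of period at most $t_0$ are isolated in each unstable leaf. So finitely many charts, each disjoint from its first $t_0$ images, meet all unit unstable discs. Treat the charts in turn. The iterates $f^t$, $|t|\le t_0$, of the discs already chosen meet each leaf in a discrete set. Each local leaf in the current chart therefore crosses a small flat disc avoiding them. Finitely many such discs suffice, and they can be placed at distinct heights.

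\medskip\noindent\textbf{(3) The perturbation.}
Let $\eta\to0$. For each $i$, place $J$ disjoint balls of radius $3\eta$ in $\{|y|\le10J\eta\}$, and call them cells. Let $Z$ be the union of the sets $\Sigma_i\times\{|y|\le10J\eta\}$, and let $Z'$ be its $\eta$-neighborhood.

Choose independent vectors $v_{ij}$, uniformly distributed in the ball of radius $\eta^K$ in $\R^d$. Cut off the Hamiltonian, or the potential form, of each constant field $v_{ij}$. This gives a conservative map $h$, supported in $Z$ and $O(\eta)$-close to the identity in $C^r$. It equals the translation by $v_{ij}$ on the product of the inner three quarters of $\Sigma_i$ with the inner two thirds of the $j$-th cell. Put $g=f\circ h$ and $T=\lceil A\log\eta^{-1}\rceil$.

Let $D$ be a local unstable leaf of $f$ through the concentric half of $\Sigma_i$. Let $D_j$ be its part over the inner third of the $j$-th cell. Call $j$ \emph{good} if $D_j+v_{ij}$ contains a point $w\notin K_T$ with $f^tw\notin Z'$ for $1\le t\le T$.

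There are no visits to $Z'$ at times $1\le t\le t_0$. For $t>t_0$, apply \eqref{dist} with $l=1$ and $R=\min(\eta\lambda^{-t},\rho_1)$, where $\rho_1$ is smaller than the distances between the $\Sigma_i$. The proportion of $D_j+v_{ij}$ that visits $Z'$ by time $T$ is at most
\[
C\sum_{t>t_0}(J\lambda^t)^{d_u}+CT(J\eta/\rho_1)^{d_u}<\tfrac12.
\]
So $j$ is good unless half of $D_j+v_{ij}$ lies in $K_T$. By Fubini's theorem and Markov's inequality, the latter has probability $O(\eta^{Ac_1-Kd})$, which is less than $\eta^{Ac_1/2}$. The probability that no $j$ is good is therefore at most $\eta^{JAc_1/2}$.

By H\"older continuity, $O(\eta^{-d(K+1+A\log\Lambda)/\theta})$ local leaves approximate all the leaves $D$ within $\eta^{K+1}\Lambda^{-T}$. By the choice of $J$, we can fix the $v_{ij}$ so that each of these leaves has a good cell. Then \emph{every} $D$ contains a point of $Z$ whose $g$-orbit follows the $f$-orbit of some $w$, stays outside $Z$, and enters $U$.

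\medskip\noindent\textbf{(4) Conclusion.}
Suppose that the forward iterates of some unstable disc of $g$ miss $U$. Take an interior point of this disc given by Step 1, and let $z$ be one of its $\omega$-limit points. The whole orbit of $z$ stays $3\rho$ away from $\Sigma^0$, so it is also an $f$-orbit. All iterates of $W^u_g(z)$ miss $U$.

The unit unstable disc of $f$ about $z$ crosses the concentric half of some $\Sigma_i$. Let $D$ be the corresponding component of its intersection with $Z$. The sets $f^{-t}D$ avoid $Z$ for $1\le t\le t_0$ by Step 2. They avoid $Z$ for $t\ge t_1$ because they are within $\rho$ of $f^{-t}z$. Hence $g^{-t}=f^{-t}$ on $D$ for all $t\ge0$, and $D\subset W^u_g(z)$. This contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Fix $\lambda,\Lambda,L$ valid in a $C^1$ neighborhood of $f$. Let $\delta_0$ be the constant of Theorem~\ref{A}, and put $\delta=\delta_0/(2C_0)$. Suppose first that $f$ has a $\delta$-trap, and let $U$ be given by Lemma~\ref{trap}. Apply Proposition~\ref{reach} to $f$, and then, with a much smaller perturbation, to the inverse of the resulting map. We obtain a $\delta$-neutral map $g$, arbitrarily $C^\infty$-close to $f$. By Lemma~\ref{unif}, all maps $C^1$-close to $g$ are $\delta_0$-neutral. By Theorem~\ref{A}, $g$ is $C^1$-stably ergodic.

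Now let $f$ have an elliptic saddle-center $p$ of period $\pi$. A small perturbation makes the center multipliers non-resonant. For any $r'$, the Birkhoff normal form gives Darboux coordinates in which $f^\pi$ agrees to order $r'$ with $A\circ\exp X_h$. Here $A=Df^\pi(p)$, and $h$ is a polynomial Hamiltonian invariant under the semisimple part of $A$.

No monomial of $h$ is linear in the hyperbolic variables, and on the center plane $h$ depends only on the actions. So $A\circ\exp X_h$ preserves this plane and the actions on it. Cut off the generating function of the discrepancy in a tiny ball. This $C^{r'-1}$-small perturbation makes $f^\pi$ equal to $A\circ\exp X_h$ near $p$. The orbits of small invariant balls in the center plane are then $\delta$-traps, and the first case applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Consider the symplectomorphisms that are either Anosov, or uniformly accessible with an elliptic saddle-center for some partially hyperbolic splitting. They form a $C^1$-open set. By Theorem~\ref{C} and the ergodicity of Anosov maps, it suffices to prove that this set is dense.

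In a given open set of partially hyperbolic symplectomorphisms, choose a map and a splitting with the smallest center dimension. Restrict to a neighborhood where this splitting persists. If the center is trivial, we are done. Otherwise, accessibility holds on an open and dense subset, by Dolgopyat and Wilkinson \cite{DW}. For each $L$, the $L$-accessible maps form a closed set. By Baire's theorem, we may restrict further to an open set of $L$-accessible maps.

By \cite[Theorem~3.5]{ABW}, minimality of the center dimension allows a $C^1$-small perturbation that creates a periodic point with all center multipliers of modulus one. Write its center derivative as $S\exp e$, with $S$ semisimple and $e$ nilpotent and commuting with $S$. If $e\neq0$, complete $e$ to an $\mathfrak{sl}_2$-triple in the centralizer of $S$, with opposite nilpotent $e'$. For $t>0$, the matrix $S\exp(e-te')$ is semisimple with spectrum on the unit circle. It can be approximated by symplectic matrices whose spectrum on the unit circle is simple and non-real. A local perturbation realizes such a matrix and produces an elliptic saddle-center.
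\end{proof}

\begin{thebibliography}{99}
\bibitem{ABW} A. Avila, J. Bochi, A. Wilkinson, Nonuniform center bunching and the genericity of ergodicity among $C^1$ partially hyperbolic symplectomorphisms, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).
\bibitem{ACW} A. Avila, S. Crovisier, A. Wilkinson, $C^1$ density of stable ergodicity, \emph{Adv. Math.} 379 (2021).
\bibitem{BDV} C. Bonatti, L. J. D\'iaz, M. Viana, \emph{Dynamics Beyond Uniform Hyperbolicity}, Springer, 2005.
\bibitem{BP} M. Brin, Ya. Pesin, Partially hyperbolic dynamical systems, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 38 (1974).
\bibitem{BDP} K. Burns, D. Dolgopyat, Ya. Pesin, Partial hyperbolicity, Lyapunov exponents and stable ergodicity, \emph{J. Stat. Phys.} 108 (2002).
\bibitem{BW} K. Burns, A. Wilkinson, On the ergodicity of partially hyperbolic systems, \emph{Ann. of Math.} 171 (2010).
\bibitem{Co} B. Cooper, Stable ergodicity of expanding on average partially hyperbolic diffeomorphisms with two-dimensional center, arXiv:2610.24946.
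\bibitem{CYZ} S. Crovisier, D. Yang, J. Zhang, Empirical measures of partially hyperbolic attractors, \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{DW} D. Dolgopyat, A. Wilkinson, Stable accessibility is $C^1$ dense, \emph{Ast\'erisque} 287 (2003).
\bibitem{EPZ} A. Eskin, R. Potrie, Z. Zhang, Geometric properties of partially hyperbolic measures and applications to measure rigidity, arXiv:2302.12981.
\bibitem{GT} V. Gelfreich, D. Turaev, Arnold diffusion in a priori chaotic symplectic maps, \emph{Comm. Math. Phys.} 353 (2017).
\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{Jo} J.-L. Journ\'e, A regularity lemma for functions of several variables, \emph{Rev. Mat. Iberoamericana} 4 (1988).
\bibitem{LT} D. Li, D. Turaev, Symplectic blenders near whiskered tori and persistence of saddle-center homoclinics, arXiv:2603.20830.
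\bibitem{LMM} R. de la Llave, J. M. Marco, R. Moriy\'on, Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation, \emph{Ann. of Math.} 123 (1986).
\bibitem{Mo} J. Moser, On invariant curves of area-preserving mappings of an annulus, \emph{Nachr. Akad. Wiss. G\"ottingen} (1962).
\bibitem{PS} C. Pugh, M. Shub, Stable ergodicity and julienne quasi-conformality, \emph{J. Eur. Math. Soc.} 2 (2000).
\bibitem{PSW} C. Pugh, M. Shub, A. Wilkinson, H\"older foliations, \emph{Duke Math. J.} 86 (1997).
\bibitem{RRTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, New criteria for ergodicity and nonuniform hyperbolicity, \emph{Duke Math. J.} 160 (2011).
\bibitem{Ts} M. Tsujii, Exponential mixing for generic volume-preserving Anosov flows in dimension three, \emph{J. Math. Soc. Japan} 70 (2018).
\bibitem{Wi} A. Wilkinson, The cohomological equation for partially hyperbolic diffeomorphisms, \emph{Ast\'erisque} 358 (2013).
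\end{thebibliography}

\end{document}
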